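\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Ten}{\mathrm{T}}
\newcommand{\Sym}{\mathrm{S}}
\newcommand{\pt}{\mathbin{\widehat{\otimes}}}
\DeclareMathOperator{\dg}{dg}
\DeclareMathOperator{\db}{db}
\DeclareMathOperator{\pd}{pd}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\VE}{VE}
\DeclareMathOperator{\Lim}{Lim}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\pr}{pr}
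\DeclareMathOperator{\id}{id}

\title{Symbols of Bounded Homotopies and the\\
Homological Dimension of $C^*$-Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We attach polynomial symbols to bounded homotopies of bar resolutions and use
them to show that such homotopies rarely exist. It follows that $C[0,1]$, the
compact operators and the disc algebra have infinite global dimension and
infinite Hochschild dimension. This answers old questions in the homology of
Banach algebras. More generally, we compute both dimensions for every separable
$C^*$-algebra: they agree and take only the values $0$, $2$ and $\infty$. We
also show that they are infinite for every proper uniform algebra, and that no
$C^*$-algebra has global dimension one.
\end{abstract}

\tableofcontents

\section{Introduction}

Hochschild cohomology with bounded cochains governs the extensions and the
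perturbations of a Banach algebra \cite{Kam62,Joh72,Hel89}. Its most basic
invariant is the degree in which it stops. The \emph{bidimension} $\db A$ of a
Banach algebra $A$ is the smallest $n$ such that $\HH^{n+1}(A,E)=0$ for all
Banach bimodules $E$. Its one-sided companion is the \emph{global dimension}
$\dg A$, the supremum of the projective dimensions of the left Banach modules.
One always has $\dg A\le\db A$.

For the regular functions on a smooth affine variety the analogous number is
the dimension of the variety, in accordance with the
Hochschild--Kostant--Rosenberg theorem \cite{HKR62}. Banach algebras behave
differently. Helemskii's global dimension theorem \cite{Hel72} says that
$\dg A\ge2$ for every infinite-dimensional Banach function algebra, and the
value $2$ is attained by $c_0$. Lykova \cite{Lyk86} proved the same lower bound
for infinite-dimensional CCR algebras, and Aristov \cite{Ari95} for further
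classes of separable $C^*$-algebras. Metrizable compact spaces of finite
Cantor--Bendixson height are also understood, see \cite{Tab06}. In the other
direction, Moran \cite{Mor78} found a non-metrizable compact space $\Omega$
with $\dg C(\Omega)=\infty$.

This leaves out the most familiar algebras. Computing the dimensions of
$C[0,1]$, of the compact operators $\mathcal K(\ell^2)$ and of the disc algebra
is an old problem, as is extending the global dimension theorem to all
$C^*$-algebras. We refer to \cite{Hel89,Hel94} for this circle of questions. To
the best of our knowledge, nothing beyond the lower bound $2$ was known for
these three algebras. The known vanishing theorems do not decide the matter,
since they concern special coefficients. This applies to Johnson's theory of
amenability \cite{Joh72}, which treats dual bimodules, and to the recent
preprint \cite{OAI26} on von Neumann algebras with coefficients in themselves.

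Finite dimension means that the bar resolution has bounded homotopies in high
degrees. For smooth functions, Dippell, Esposito, Schnitzer and Waldmann
\cite{DESW24} recently showed how to handle homotopies of Hochschild complexes.
A symbol calculus first moves the problem to the tensor algebra
$\Ten^\bullet\Sym V$ over a symmetric algebra. A van Est map then compares the
latter with the exterior algebra $\Lambda^\bullet V$.

\medskip
\emph{We develop a symbol calculus for bounded operators, which produces
obstructions to homotopies, and use it to determine the homological dimensions
of all separable $C^*$-algebras and all proper uniform algebras.}
\medskip

For $C[0,1]$ the proof takes the following form.
\begin{enumerate}
\item Bounded multilinear operators on continuous functions are not
differential, so a new symbol calculus is needed. We evaluate an operator at
points which approach one another on ever smaller scales and pass to a limit.
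Boundedness forces the limit to depend only on the values of the arguments at
these points. The projective tensor norm makes it independent of the order of
the points. Continuity allows two points to collide. The result is a symbol in
$\Ten^\bullet\Sym V$, where $\dim V$ is the number of arguments.
\item A homotopy in degree $n$ then yields an identity in $\Ten^n\Sym V$ with
$\dim V=n$. The van Est differentiation map of \cite{DESW24} turns it into the
false statement $\Lambda^nV=0$.
\end{enumerate}
The compact operators have no such points. There we take symbols with respect
to the test functionals instead, and norm estimates replace the second step. We
obtain the following results.
\begin{itemize}
\item Say that a $C^*$-algebra has \emph{finite height} if it has a finite
composition series whose quotients are $c_0$-sums of matrix algebras. For every
separable $C^*$-algebra, Theorem~\ref{thm:Cstar} gives
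\[
\dg A=\db A=
\begin{cases}
0&\text{if $A$ is finite-dimensional,}\\
2&\text{if $A$ is infinite-dimensional of finite height,}\\
\infty&\text{otherwise.}
\end{cases}
\]
The last case needs no separability. It contains $C[0,1]$, $\ell^\infty$,
$\mathcal K(\ell^2)$, $\mathcal B(\ell^2)$ and all infinite-dimensional simple
$C^*$-algebras.
\item The global dimension theorem holds for all $C^*$-algebras, see
Corollary~\ref{cor:gdt}.
\item Every uniform algebra $A\subsetneq C(\Omega)$ has $\dg A=\db A=\infty$,
see Theorem~\ref{thm:uniform}.
\item In contrast, $\HH^n(C(\Omega),C(\Omega))=0$ for all $n\ge1$ and all
compact metric spaces $\Omega$, with an explicit global homotopy, see
Theorem~\ref{thm:homotopy}.
\end{itemize}

Several classical devices enter the proofs. Our iterated limits are a variant
of the spreading models of Brunel and Sucheston \cite{BS74}. The unboundedness
of triangular truncation, see \cite{KP70}, already lies behind Helemskii's
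lower bound $2$. The splitting in Lemma~\ref{lem:split} is the usual argument
of Helemskii and Lykova for the projectivity of ideals, see \cite{Hel89}.

Part~\ref{part:symbols} is elementary and does not involve modules.
Section~\ref{sec:vanest} contains the van Est obstruction and
Section~\ref{sec:words} the existence theorem for symbols.
Part~\ref{part:banach} begins with the bar resolution in
Section~\ref{sec:bar}. Sections~\ref{sec:peak} and~\ref{sec:irreps} produce
modules of infinite projective dimension, and Section~\ref{sec:positive}
constructs the homotopies which do exist. The dimension theorems are assembled
in Section~\ref{sec:theorems}. Appendix~\ref{sec:average} records two averaging
estimates.

\part{Symbols in the Tensor Algebra of the Symmetric Algebra}
\label{part:symbols}

All vector spaces are complex. In this part $V$ denotes the dual of $\C^n$,
with the coordinates $t_1,\dots,t_n$ as basis. We identify
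$\Ten^k\Sym V=(\Sym V)^{\otimes k}$ with the polynomial functions of $k$
vectors in $\C^n$.

\section{The Van Est Obstruction}
\label{sec:vanest}

\begin{definition}[Symbol]
An \emph{$n$-linear symbol with $k$ arguments} is an element
$\sigma\in\Ten^k\Sym V$ of the form
\[
\sigma(v_1,\dots,v_k)
=\sum_{\kappa\colon\{1,\dots,n\}\to\{1,\dots,k\}}
c_\kappa\, t_1(v_{\kappa(1)})\cdots t_n(v_{\kappa(n)}),
\qquad c_\kappa\in\C.
\]
\end{definition}

Equivalently, $\sigma$ is linear in $(t_l(v_1),\dots,t_l(v_k))$ for each $l$.
Setting some arguments of a symbol equal to zero gives a symbol again.

The bar differential $\partial_V\colon\Ten^{k+1}\Sym V\to\Ten^k\Sym V$ is
\[
(\partial_V\sigma)(v_1,\dots,v_k)
=\sigma(0,v_1,\dots,v_k)
+\sum_{i=1}^k(-1)^i\sigma(\dots,v_i,v_i,\dots)
+(-1)^{k+1}\sigma(v_1,\dots,v_k,0).
\]
Up to signs it is the transpose of the coalgebra differential used in
\cite{DESW24}. The van Est differentiation map of that paper is
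\[
\VE\colon\Ten^k\Sym V\longrightarrow\Lambda^kV,
\qquad
\VE(X_1\otimes\dots\otimes X_k)=\pr_VX_1\wedge\dots\wedge\pr_VX_k,
\]
where $\pr_V$ takes the linear part of a polynomial.

\begin{lemma}
\label{lem:VE}
We have $\VE\circ\,\partial_V=0$.
\end{lemma}
\begin{proof}
Let $X=X_1\otimes\dots\otimes X_{k+1}$, and let $Y_i$ be $X_i(0)$ times the
wedge product of the $\pr_VX_j$ with $j\ne i$. Since
$\pr_V(X_iX_{i+1})=X_i(0)\pr_VX_{i+1}+X_{i+1}(0)\pr_VX_i$, we get
\[
\VE(\partial_VX)=Y_1+\sum_{i=1}^k(-1)^i(Y_i+Y_{i+1})+(-1)^{k+1}Y_{k+1}=0.
\qedhere
\]
\end{proof}

Let $\mu_i\colon\C^n\to\C^{n-1}$ replace the coordinates $t_i,t_{i+1}$ by their
product. We write $\mu_i^*$ for the pull-back in all arguments.

\begin{proposition}[No homotopy on the level of symbols]
\label{prop:obstruction}
Let $n\ge2$. There is no pair consisting of an $n$-linear symbol $\sigma$ with
$n+1$ arguments and an $(n-1)$-linear symbol $\tau$ with $n$ arguments such
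that
\begin{equation}
\label{eq:obstruction}
t_1\otimes\dots\otimes t_n
=\partial_V\sigma+\sum_{i=1}^{n-1}(-1)^i\mu_i^*\tau.
\end{equation}
\end{proposition}
\begin{proof}
Every monomial of $\mu_i^*\tau$ has a tensor factor divisible by $t_it_{i+1}$,
so $\VE(\mu_i^*\tau)=0$. By Lemma~\ref{lem:VE}, equation
\eqref{eq:obstruction} would imply $t_1\wedge\dots\wedge t_n=0$.
\end{proof}

\section{Words and Their Symbols}
\label{sec:words}

Fix $n\ge1$ and an ordered list of $k$ labels, called \emph{marks}.

\begin{definition}[Word]
A \emph{step} is a tuple $p=(p^1,\dots,p^n)$ of polynomials without constant
term in one variable $\zeta$. Its \emph{increment} is $p(1)\in\C^n$. A
\emph{word} $w$ is a finite sequence of steps and marks in which each mark
occurs exactly once, in the prescribed order. Write $p_j$ for the step at
position $j$, with $p_j=0$ if this position carries a mark. The \emph{value} at
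position $j$ and the \emph{norm} of $w$ are
\[
w(j)=\sum_{i\le j}p_i(1)\in\C^n,
\qquad
\|w\|=\max_j\,\sup_{|\zeta|\le1}\|w(j-1)+p_j(\zeta)\|_\infty .
\]
\end{definition}

One should think of a piecewise polynomial path which starts at $0$ and passes
through $k$ marked points. Given a word of length $N$ and elements
$e_1,\dots,e_N$ of an algebra, we put
\begin{equation}
\label{eq:fw}
f_l(w)=\sum_{j=1}^Np_j^l(e_j),\qquad l=1,\dots,n.
\end{equation}

\begin{lemma}
\label{lem:evaluate}
Let $e_1,\dots,e_N$ be normal contractions in a $C^*$-algebra with
$e_ie_j=e_je_i=e_j$ for $i<j$.
\begin{enumerate}
\item We have $\|f_l(w)\|\le\|w\|$.
\item For $1\le i<n$ there is a word $\mu_iw$ with $n-1$ components,
independent of the $e_j$, such that
$f(\mu_iw)=(f_1(w),\dots,f_i(w)f_{i+1}(w),\dots,f_n(w))$. It has the same marks
as $w$ and the values $\mu_i(w(j))$.
\end{enumerate}
\end{lemma}
\begin{proof}
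By Fuglede's theorem the $e_j$ generate a commutative $C^*$-algebra. Each of
its characters sends $(e_1,\dots,e_N)$ to a tuple
$(1,\dots,1,\zeta,0,\dots,0)$ with $|\zeta|\le1$. This gives (i). For (ii), the
new component of the $j$-th step is $ap_j^{i+1}+bp_j^i+p_j^ip_j^{i+1}$, where
$a$ and $b$ are the components $i$ and $i+1$ of $w(j-1)$.
\end{proof}

\begin{definition}[Regular function]
A complex-valued function $\Phi$ on the set of words is \emph{regular} if the
following conditions hold.
\begin{enumerate}
\item[(R1)] Inserting or deleting zero steps does not change $\Phi$.
\item[(R2)] For fixed length $N$ and fixed positions of the marks, $\Phi$ is
linear in $(p_1^l,\dots,p_N^l)$ for each $l$.
\item[(R3)] There is a constant $C$ with $|\Phi(w)|\le C\|w\|^n$ for all $w$.
\item[(R4)] If a word ends with a step, deleting this step does not change
$\Phi$.
\end{enumerate}
\end{definition}

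\begin{theorem}[Existence of symbols]
\label{thm:symbol}
For every regular function $\Phi$ there is a unique $n$-linear symbol $\sigma$
such that $\Phi(w)=\sigma(v_1,\dots,v_k)$, where $v_1,\dots,v_k$ are the values
of $w$ at the marks.
\end{theorem}
\begin{proof}
Call a sequence $\ell$ of steps a \emph{loop} if its total increment is zero.
We first show that $\Phi(w_1\ell w_2)=\Phi(w_1w_2)$ for every loop. Consider
the words $w_1\ell^rw_2$ for $r\ge0$. By (R2), $\Phi(w_1\ell^rw_2)$ is a sum
over all tuples $(j_1,\dots,j_n)$ of positions. In the corresponding summand,
the $l$-th component is kept at position $j_l$ and set to zero elsewhere.
Suppose that $j_1,\dots,j_n$ meet exactly $c$ of the copies of $\ell$. By (R1)
the summand is unchanged if we move these positions, in an order-preserving
way, to any other $c$ copies. Hence
\[
\Phi(w_1\ell^rw_2)=\sum_{c=0}^n\binom rc\gamma_c
\]
with numbers $\gamma_c$ independent of $r$. Since $\ell$ is a loop, the norms
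$\|w_1\ell^rw_2\|$ are bounded. By (R3) this polynomial in $r$ is bounded on
$\N$, so it is constant. This proves the claim.

Now let $a$ and $a'$ be sequences of steps with the same total increment, and
let $b$ be a step with the opposite increment. Both $ab$ and $ba'$ are loops,
so
\[
\Phi(w_1aw_2)=\Phi(w_1aba'w_2)=\Phi(w_1a'w_2).
\]
By (R4) we may delete all steps after the last mark. Thus $w$ may be replaced
by the word in which the $i$-th mark is preceded by the single step
$(v_i-v_{i-1})\zeta$, where $v_0=0$. On these words $\Phi$ is an $n$-linear
symbol by (R2). Uniqueness holds because all values $v_1,\dots,v_k$ occur.
\end{proof}

\part{Homological Dimensions of Banach Algebras}
\label{part:banach}

We now construct regular functions from bounded operators on bar resolutions.
The homological notions are those of \cite{Hel89}. In particular, $\pt$ is the
projective tensor product, and resolutions are \emph{admissible}, that is, they
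split as complexes of Banach spaces.

\section{The Bar Resolution}
\label{sec:bar}

Adjoining a unit changes neither $\dg A$ nor $\db A$, so algebras and modules
are unital unless stated otherwise. The projective dimension $\pd X$ of a left
Banach module is the minimal length of an admissible projective resolution, and
$\db A$ is the projective dimension of the bimodule $A$. The bar resolution of
$X$ is
\[
B_n(X)=A\pt A^{\pt n}\pt X,
\qquad
\partial=\sum_{i=0}^n(-1)^i\partial_i,
\]
where $\partial_i$ multiplies the factors $a_i$ and $a_{i+1}$ of
$a_0\otimes\dots\otimes a_n\otimes a_{n+1}$, with $a_{n+1}\in X$.

\begin{lemma}[Bounded homotopies]
\label{lem:homotopies}
If $\pd X<n$, then there are bounded module maps
$h_j\colon B_j(X)\to B_{j+1}(X)$ for $j=n-1,n$ with
\begin{equation}
\label{eq:homotopy}
\partial h_n+h_{n-1}\partial=\id\qquad\text{on }B_n(X).
\end{equation}
\end{lemma}
\begin{proof}
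Any two admissible projective resolutions are homotopy equivalent, and $X$ has
one which vanishes in degree $n$.
\end{proof}

To bound a functional on $B_n(X)$ it suffices to consider elementary tensors
whose factors have norm at most one. We call them \emph{unit tensors}. Limits
over $\N$ are taken along a fixed free ultrafilter. In an iterated limit the
rightmost limit is taken first.

\section{Peak Systems and the Bounded Symbol Calculus}
\label{sec:peak}

In this section $A$ is a closed unital subalgebra of a $C^*$-algebra. We regard
$\C^d$ as the span of the first $d$ basis vectors of $\ell^2$ and denote the
first basis vector by $u$. Operators on $\C^d$ are extended by zero to
$\ell^2$.

\subsection{Peak Systems}

\begin{definition}[Peak system]
A \emph{peak system} for $A$ consists of non-empty sets
$P=P^0\supseteq P^1\supseteq\cdots$, an equivalence relation on $P$, and
contractive unital representations $\pi_x$ of $A$ on spaces $H_x=\C^{d_x}$ for
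$x\in P$, subject to the following conditions.
\begin{enumerate}
\item[(P1)] For every $x\in P$ there is a net of normal contractions $e\in A$
with $\pi_x(e)u=u$ such that $\|ae\|\to\|\pi_x(a)u\|$ and
$\|ea\|\to\|\pi_x(a)^*u\|$ for all $a\in A$.
\item[(P2)] For inequivalent $x,y\in P$ there is $b\in A$ with $\pi_x(b)=1$ and
$\pi_y(b)=0$.
\item[(P3)] For every $k$ and every $x\in P^{k+1}$ there is a net of points
$y\in P^k$ with $H_y\supseteq H_x$ which eventually leaves each equivalence
class and satisfies
$\langle\pi_y(a)\eta,\theta\rangle\to\langle\pi_x(a)\eta,\theta\rangle$ for all
$a\in A$ and $\eta,\theta\in H_x$.
\end{enumerate}
\end{definition}

\begin{example}[The interval]
For $A=C[0,1]$ take $P^k=[0,1]$ for all $k$, with equality as the equivalence
relation and $\pi_x(a)=a(x)$. The net in (P1) consists of tent functions whose
supports shrink to $x$.
\end{example}

Fix a peak system, ultrafilters refining all these nets, and points
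$o_M\in P^M$. A \emph{pair} $(x,e)$ consists of a point of $P$ and a normal
contraction in $A$. For a bounded function $\phi$ of $M$ pairs put
\[
L_M\phi=\lim_{x_1}\lim_{e_1}\cdots\lim_{x_M}\lim_{e_M}
\phi(x_1,e_1,\dots,x_M,e_M).
\]
Here $x_0=o_M$, the point $x_j$ runs through the net in $P^{M-j}$ attached to
$x_{j-1}$ by (P3), and $e_j$ runs through the net attached to $x_j$ by (P1).
For a bounded function $\phi$ of $N$ pairs we then define
\[
\Lim\phi=\lim_{m_1}\cdots\lim_{m_N}\lim_M\,
L_M\,\phi(x_{m_1},e_{m_1},\dots,x_{m_N},e_{m_N}).
\]
Only indices with $m_1<\dots<m_N\le M$ matter. The operation $\Lim$ is the
limit along an ultrafilter on the set of $N$-tuples of pairs. Thanks to the
outer limits, a pair on which $\phi$ does not depend can be omitted without
changing $\Lim\phi$.

\begin{lemma}
\label{lem:Lim}
The following statements hold.
\begin{enumerate}
\item Let $i<j$. In the limit $x_i$ and $x_j$ are inequivalent and
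$H_{x_i}\subseteq H_{x_j}$. Moreover, $\Lim$ vanishes on each of
\[
\|\pi_{x_i}(e_j)\|,\quad
\|\pi_{x_j}(1-e_i)u\|,\quad
\|\pi_{x_j}(1-e_i)^*u\|,\quad
\|e_ie_j-e_j\|,\quad
\|e_je_i-e_j\|.
\]
\item Let $\phi=\sum_\alpha\langle\pi_{x_N}(a_\alpha)\eta_\alpha,
\theta_\alpha\rangle$, where $a_\alpha\in A$ and
$\eta_\alpha,\theta_\alpha\in H_{x_{N-1}}$ depend only on the first $N-1$ pairs
and $\sum_\alpha\|a_\alpha\|\|\eta_\alpha\|\|\theta_\alpha\|$ is bounded. Then
$\Lim\phi$ does not change if $x_N$ is replaced by $x_{N-1}$.
\item Let $\psi$ be a $q$-linear form on $A$ which depends only on the first
$N-1$ pairs and has uniformly bounded norm. If $q\ge1$ and
$k_1,\dots,k_q\ge1$, then $\Lim\psi(e_N^{k_1},\dots,e_N^{k_q})=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
It suffices to prove the corresponding statements for $L_M$. For (ii), apply
(P3) successively to the points with indices $m_N,m_N-1,\dots,m_{N-1}+1$.

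The first assertion of (i) is part of (P3). Choose $b$ with $\pi_{x_i}(b)=1$
and $\pi_{x_j}(b)=0$. Then $\|\pi_{x_i}(e_j)\|\le\|be_j\|\to0$ by (P1). By (ii)
the limit of $\langle\pi_{x_j}(e_i)u,u\rangle$ is
$\langle\pi_{x_i}(e_i)u,u\rangle=1$. As $\pi_{x_j}(e_i)$ is a contraction, the
second and third norms tend to zero. By (P1) the last two norms have the same
limits as these.

For (iii), fix $\psi$ and put
$\gamma(y)=\lim_e\psi(e^{k_1},\dots,e^{k_q})$, where $e$ runs through the net
attached to $y\in P$. Let $y_1,\dots,y_r$ be pairwise inequivalent, with nets
$e^{(1)},\dots,e^{(r)}$. For $s\ne s'$ choose $b$ with $\pi_{y_s}(b)=1$ and
$\pi_{y_{s'}}(b)=0$. Then
\[
\|e^{(s)}e^{(s')}\|\le\|e^{(s)}(1-b)\|+\|be^{(s')}\|\longrightarrow0.
\]
In the ultrapower of the ambient $C^*$-algebra, the $e^{(s)}$ are therefore
normal contractions with pairwise products zero. Hence
$\lim\|\sum_sc_s(e^{(s)})^k\|\le1$ whenever $|c_s|=1$ and $k\ge1$.
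Lemma~\ref{lem:average}(ii) now gives $\sum_s|\gamma(y_s)|\le\|\psi\|$. So for
every $\varepsilon>0$ the set $\{|\gamma|\ge\varepsilon\}$ meets only finitely
many equivalence classes, and $\gamma$ tends to zero along every net in (P3).
\end{proof}

For a word $w$ of length $N$ we define $f(w)=(f_1(w),\dots,f_n(w))$ by
\eqref{eq:fw}, as a function of $N$ pairs. By Lemma~\ref{lem:Lim}(i),
Lemma~\ref{lem:evaluate} applies in the ultrapower. Its two conclusions thus
hold in the limit. Lemma~\ref{lem:Lim}(i) also gives
\begin{equation}
\label{eq:values}
\Lim\|\pi_{x_j}(f_l(w)-c)u\|=0=\Lim\|\pi_{x_j}(f_l(w)-c)^*u\|
\qquad\text{for }c=t_l(w(j)).
\end{equation}

\subsection{The Symbol of a Bounded Operator}

Let $X=\bigoplus_{x\in P}H_x$ be the Hilbert sum. Write $\xi_x$ for the
components of $\xi\in X$, and let $u_x\in X$ be the vector $u$ in the summand
$H_x$. For points $y=(y_0,\dots,y_{k+1})$ of $P$ we define a functional of norm
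at most one on $B_k(X)$ by
\begin{equation}
\label{eq:ev}
\ev_y(a_0\otimes\dots\otimes a_k\otimes\xi)
=\langle\pi_{y_0}(a_0)\cdots\pi_{y_k}(a_k)\,\xi_{y_{k+1}},u\rangle .
\end{equation}
Since each $\pi_x$ is multiplicative, we have
\begin{equation}
\label{eq:evd}
\ev_y\circ\,\partial
=\sum_{i=0}^{k+1}(-1)^i\ev_{(y_0,\dots,y_i,y_i,\dots,y_{k+1})}.
\end{equation}
The \emph{kernel} of a bounded linear map $h\colon B_n(X)\to B_k(X)$ is
\[
\hat h(f;y)
=\ev_y\bigl(h(1\otimes f_1\otimes\dots\otimes f_n\otimes u_{y_{k+1}})\bigr).
\]

\begin{proposition}[Symbol calculus for bounded operators]
\label{prop:calculus}
Let $n\ge1$. For every bounded linear map $h\colon B_n(X)\to B_k(X)$ there is
an $n$-linear symbol $\sigma_h$ with $k+2$ arguments such that
\begin{equation}
\label{eq:calculus}
\Lim\hat h\bigl(f(w);x_{j_0},\dots,x_{j_{k+1}}\bigr)
=\sigma_h\bigl(w(j_0),\dots,w(j_{k+1})\bigr).
\end{equation}
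Here $j_0,\dots,j_{k+1}$ are the marked positions of $w$, in any order. They
are pairwise distinct, except that one coincidence $j_i=j_{i+1}$ is allowed.
\end{proposition}
\begin{proof}
Partition $\{0,\dots,k+1\}$ into intervals according to the coincidences among
the $j_i$, and use these intervals as marks.

\emph{Step 1: fixed order.} For a fixed partition and a fixed order of the
marks, the left hand side of \eqref{eq:calculus} is a regular function of $w$.
Indeed, (R1) holds because unused pairs can be omitted, and (R2) is clear.
Condition (R3) holds with $C=\|h\|$ by Lemma~\ref{lem:evaluate}(i). For (R4),
expand multilinearly and apply Lemma~\ref{lem:Lim}(iii) to every term which
contains the last $e_N$. By Theorem~\ref{thm:symbol} we obtain a symbol for
each partition and each order.

\emph{Step 2: the order does not matter.} It suffices to interchange two marks
$\alpha$ and $\beta$ which are adjacent in the order. We name them so that the
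interval $\alpha$ lies to the left of $\beta$ in $\{0,\dots,k+1\}$. Fix values
for all marks, say $v$ for $\alpha$ and $v'$ for $\beta$. Let $c$ be the
resulting limit if $\alpha$ comes first, and $c'$ the limit if $\beta$ comes
first. With the step $p=(v'-v)\zeta$, consider the sequence
\[
w_1\,\bigl(\,0,\ p,\ 0,\ -p\,\bigr)^r\,w_2 .
\]
Here $w_1$ and $w_2$ carry the other marks with their given values, and $w_1$
has total increment $v$. For $1\le s,s'\le r$ place $\alpha$ at the first zero
of the $s$-th copy and $\beta$ at the second zero of the $s'$-th copy. Let
$y(s,s')$ be the corresponding tuple of points. The elements $f_l$ do not
depend on $s,s'$, and $\Lim\|f_l\|\le C_0$ with $C_0$ independent of $r$. By
Step~1,
\[
M_{ss'}=\Lim\hat h(f;y(s,s'))
\]
equals $c$ for $s\le s'$ and $c'$ for $s>s'$. We claim that every $r\times r$
matrix $b$, with its operator norm, satisfies
\begin{equation}
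\label{eq:schur}
\Bigl|\sum_{s,s'}b_{ss'}M_{ss'}\Bigr|\le r\,\|b\|\,\|h\|\,C_0^n.
\end{equation}
Cut the product in \eqref{eq:ev} between the intervals $\alpha$ and $\beta$. On
a unit tensor this gives $\ev_{y(s,s')}=\langle\eta_{s'},\theta_s\rangle$ with
vectors of norm at most one, and
\[
\Bigl|\sum_{s,s'}b_{ss'}\langle\eta_{s'},\theta_s\rangle\Bigr|
\le\|b\|\sqrt r\,\Bigl(\sum_{s'}\|\eta_{s'}\|^2\Bigr)^{1/2}.
\]
If $k+1\notin\beta$, the argument of $h$ is independent of $s,s'$, and
\eqref{eq:schur} follows. If $k+1\in\beta$, let $z_1,\dots,z_r$ be the $r$
possible points at the mark $\beta$. They are distinct in the limit, and
$\|\eta_{s'}\|\le\|\xi_{z_{s'}}\|$. Put
$\Lambda_{s'}=\sum_sb_{ss'}\ev_{y(s,s')}$. For all choices of signs we then
have
\[
\Bigl\|\sum_{s'}\pm\Lambda_{s'}\Bigr\|\le\sqrt r\,\|b\|,
\qquad
\Bigl\|\sum_{s'}\pm u_{z_{s'}}\Bigr\|=\sqrt r.
\]
So \eqref{eq:schur} follows from Lemma~\ref{lem:average}(i).

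Now take $b_{ss'}=1/(s'-s)$ for $s\ne s'$ and $b_{ss}=0$. Hilbert's inequality
gives $\|b\|\le\pi$. The left hand side of \eqref{eq:schur} equals
$|c-c'|\sum_{s<s'}1/(s'-s)$, and this sum grows like $r\log r$. Hence $c=c'$.

\emph{Step 3: coincidences.} Let $\sigma_h$ be the symbol for the partition
into singletons, and let $0\le i\le k$. Choose values $v_0,\dots,v_{k+1}$ with
$v_i=v_{i+1}$. By Step~2 we can compute $\sigma_h(v_0,\dots,v_{k+1})$ from a
word whose last two letters are the mark $\{i+1\}$ followed by the mark
$\{i\}$. Since $i\le k$, the last pair enters only through the factor
$\pi_{y_i}(a_i)$ in \eqref{eq:ev}. The vectors on both sides of this factor lie
in $H_{y_{i+1}}$, because the spaces increase. By Lemma~\ref{lem:Lim}(ii) we
may replace $y_i$ by $y_{i+1}$. The result is the symbol of the partition
containing $\{i,i+1\}$, which again is independent of the order.
\end{proof}

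\begin{theorem}[Peak systems force infinite dimension]
\label{thm:peak}
If $A$ has a peak system, then the module $X=\bigoplus_{x\in P}H_x$ satisfies
$\pd X=\infty$.
\end{theorem}
\begin{proof}
Otherwise \eqref{eq:homotopy} holds for some $n\ge2$. Let
$v_1,\dots,v_n\in\C^n$. Choose a word $w$ with $n+2$ marks at which it has the
values $0,v_1,\dots,v_n,0$. Let $y=(y_0,\dots,y_{n+1})$ be the points at these
marks, put $f=f(w)$, and consider
\[
z=1\otimes f_1\otimes\dots\otimes f_n\otimes u_{y_{n+1}}.
\]
We apply $\Lim\ev_y$ to the identity $z=\partial h_nz+h_{n-1}\partial z$. Let
$\sigma$ and $\tau$ arise from $\sigma_{h_n}$ and $\sigma_{h_{n-1}}$ by setting
the first and the last argument equal to zero.

By \eqref{eq:values}, the left hand side gives $t_1(v_1)\cdots t_n(v_n)$. By
\eqref{eq:evd} and Proposition~\ref{prop:calculus}, the term $\partial h_nz$
gives $(\partial_V\sigma)(v_1,\dots,v_n)$. For $0<i<n$, the term
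$h_{n-1}\partial_iz$ gives $(\mu_i^*\tau)(v_1,\dots,v_n)$ by
Lemma~\ref{lem:evaluate}(ii). The term $h_{n-1}\partial_0z$ gives zero, since
$h_{n-1}$ is a module map and $\pi_{y_0}(f_1)^*u\to0$. The term
$h_{n-1}\partial_nz$ gives zero since $f_nu_{y_{n+1}}\to0$. We arrive at
\eqref{eq:obstruction}, contradicting Proposition~\ref{prop:obstruction}.
\end{proof}

\section{Infinite-Dimensional Irreducible Representations}
\label{sec:irreps}

In this section $A$ is a unital $C^*$-algebra with an irreducible
representation on an infinite-dimensional Hilbert space $H$. We write $a\eta$
for the action and put $X=\ell^2(\N,H)$, where $\N=\{1,2,\dots\}$. The entries
of $\xi\in X$ are denoted by $\xi_j\in H$.

\subsection{Triangular Matrix Units}

The algebra $A$ need not contain a copy of the compact operators. The following
substitute is enough.

\begin{lemma}
\label{lem:units}
There are orthonormal vectors $\delta_i\in H$ and elements $E_{ij}\in A$, for
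$i,j\in\N$, with the following properties.
\begin{enumerate}
\item We have $E_{ij}\delta_j=\delta_i$ and $E_{ij}^*\delta_i=\delta_j$.
\item We have $\|\sum c_{ij}E_{ij}\|\le\|c\|$ for every finite scalar matrix
$c$.
\item We have $\|E_{ij}E_{jk}-E_{ik}\|\to0$ as $k\to\infty$.
\end{enumerate}
\end{lemma}
\begin{proof}
The image of $A$ is an infinite-dimensional $C^*$-algebra, so some self-adjoint
element of $A$ acts on $H$ with infinite spectrum. Functional calculus gives
pairwise orthogonal positive contractions $b_i\in A$ and unit vectors
$\delta_i$ with $b_i\delta_i=\delta_i$. These vectors are orthonormal. By
Kadison's transitivity theorem there are unitaries $U_i\in A$ with
$U_i\delta_1=\delta_i$. Put
\[
W_i=b_iU_i,\qquad d_i=W_i^*W_i,\qquad
g=\sum_{i\ge1}2^{-i}d_i,\qquad E_{ij}=W_i\,g^j\,W_j^*.
\]
Then $g\delta_1=\delta_1$, which gives (i). All finite sums
$\sum W_iW_i^*=\sum b_i^2$ are at most $1$. So the row $(W_i)$ and the column
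$(g^jW_j^*)$ are contractions, which gives (ii). From
$0\le1-d_j\le2^j(1-g)$ we get
\[
\|(1-d_j)g^k\|^2\le2^j\|g^{2k}(1-g)\|\longrightarrow0.
\]
Also $\|(1-g^j)g^k\|\to0$. Since
$E_{ij}E_{jk}-E_{ik}=W_i(g^jd_j-1)g^kW_k^*$, this proves (iii).
\end{proof}

Let $\delta_{i,j}\in X$ have the entry $\delta_i$ at place $j$ and zeros
elsewhere. Fix $n\ge2$. For $i=(i_0<\dots<i_{n+1})$ put
\[
z_i=1\otimes E_{i_0i_1}\otimes\dots\otimes E_{i_{n-1}i_n}
\otimes\delta_{i_n,i_{n+1}}\in B_n(X).
\]
For bounded operators $S_0,\dots,S_k$ on $H$ we define a functional on $B_k(X)$
by
\begin{equation}
\label{eq:Lambda}
\Lambda_i[S_0,\dots,S_k](a_0\otimes\dots\otimes a_k\otimes\xi)
=\langle a_0S_0a_1S_1\cdots a_kS_k\,\xi_{i_{n+1}},\delta_{i_0}\rangle.
\end{equation}

\subsection{The Symbol and Its Coefficients}

Let $h\colon B_n(X)\to B_{n+1}(X)$ be bounded and linear. Write each of the
countably many elements $hz_i$ as an absolutely convergent series of elementary
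tensors. Choose a separable closed subspace $H_0\subseteq H$ which contains all
$\delta_j$ and all entries of the vectors in these series, and which is
invariant under all elements of $A$ in these series. Choose finite rank
projections $Q_1\le Q_2\le\cdots$ increasing to the projection onto $H_0$, with
$Q_m\delta_j=\delta_j$ for $j<m$ and $Q_m\delta_j=0$ for $j\ge m$.

A \emph{layer} is a triple of integers $m<i<m'$, together with the projection
$R=Q_{m'}-Q_m$. A \emph{configuration} consists of $n+2$ layers, each lying
entirely above the previous one. It provides indices $i_0<\dots<i_{n+1}$ and
pairwise orthogonal projections $R_0,\dots,R_{n+1}$ with
$R_l\delta_{i_l}=\delta_{i_l}$. In this section $\Lim$ denotes the iterated
limit over all integer variables, with the largest variable innermost. As
before, unused variables can be inserted or omitted. For $0\le\nu\le n+1$ we
put
\[
D_\nu[S]=\Lambda_i[R_0,\dots,R_{\nu-1},S,R_\nu,\dots,R_n](hz_i),
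\qquad
c_{\nu,\lambda}=\Lim D_\nu[R_\lambda].
\]

\begin{lemma}
\label{lem:expand}
We have $\Lim D_\nu[1]=\lim_m\Lim D_\nu[Q_m]
+\sum_{\lambda=0}^{n+1}c_{\nu,\lambda}$.
\end{lemma}
\begin{proof}
Consider words with $n+2$ components and $n+2$ marks. Attach integers
$m_1<\dots<m_N$ to the positions, put $e_j=1-Q_{m_j}$, and let $i$ consist of
the integers at the marks. Then
\[
\Phi(w)=\Lim\Lambda_i[f(w)](hz_i)
\]
is regular. Indeed, (R1) and (R2) are clear, and (R3) follows from
Lemma~\ref{lem:evaluate}(i). Condition (R4) holds because all operators in
question preserve $H_0$, on which $e_N$ tends to zero strongly. By
Theorem~\ref{thm:symbol}, $\Phi$ depends only on the values at the marks.

The projection $R_\lambda$ is a component with value $1$ at the mark $\lambda$
and value $0$ at the other marks. If $m$ is an additional smallest variable,
then $1-Q_m$ is a component with value $1$ at all marks. It may therefore be
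replaced by $\sum_\lambda R_\lambda$.
\end{proof}

\begin{lemma}[Vanishing of coefficients]
\label{lem:vanish}
The following statements hold.
\begin{enumerate}
\item For every fixed $m$ we have $\Lim D_\nu[Q_m]=0$.
\item If $\lambda\notin\{\nu-1,\nu\}$, then $c_{\nu,\lambda}=0$.
\item We have $c_{n+1,n+1}=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Call the number in question $c$. In each case we introduce more variables to
obtain a finite family of configurations, with elements $z_s$ and functionals
$\Lambda_s$, such that $\Lim\Lambda_s(hz_s)=c$ for all $s$. We then apply
Lemma~\ref{lem:average}(i) and pass to the limit. The functionals are evaluated
on a unit tensor $a_0\otimes\dots\otimes a_{n+1}\otimes\xi$.

(i) Take $r$ configurations, each entirely above the previous one. By
Lemma~\ref{lem:units}(ii) and Lemma~\ref{lem:average}(ii) we have
$\|\sum_s\pm z_s\|\le\sqrt r$. Moving the factors to the left of $Q_m$ to the
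other side of the inner product gives
\[
|\Lambda_s|\le\|Q_ma_\nu^*\theta_s\|\,\|\xi_{i_{n+1}(s)}\|.
\]
Here $\theta_s=\delta_{i_0(s)}$ if $\nu=0$. Otherwise $\theta_s$ is a vector of
norm at most one in the range of the projection $R_{\nu-1}$ of the $s$-th
configuration. The $\theta_s$ are orthogonal, so
$\sum_s\|Q_ma_\nu^*\theta_s\|^2\le d$, where $d$ is the rank of $Q_m$. Hence
$\sum_s|\Lambda_s|\le\sqrt d$ and $r|c|\le\|h\|\sqrt{dr}$. Let $r\to\infty$.

(ii) Replace each of the $n+2$ layers by $r$ consecutive layers. Every
$s=(s_0,\dots,s_{n+1})\in\{1,\dots,r\}^{n+2}$ selects a configuration. With a
primitive $r$-th root of unity $\omega$ and independent random signs
$\alpha_{l,a}$ we put
\[
\epsilon_s=\prod_{l=0}^{n+1}\alpha_{l,s_l}\prod_{l=1}^{n+1}\omega^{s_{l-1}s_l}.
\]
These random variables are orthonormal, and $\sum_s\epsilon_sz_s$ is an
elementary tensor. The matrix $(\omega^{ab})$ has operator norm $\sqrt r$ and
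Hilbert--Schmidt norm $r$. Hence
\[
\Bigl\|\sum_s\epsilon_sz_s\Bigr\|\le r^{n/2+1}.
\]

From left to right, the projections in $\Lambda_s$ carry the labels
$0,\dots,\nu-1,\lambda,\nu,\dots,n$. We append the label $n+1$, which stands
for taking the entry $\xi_{i_{n+1}}$. By assumption $\lambda$ occurs twice in
this list, with some other label $\rho$ in between. Writing $R_\rho=R_\rho^2$
and cutting there gives $\Lambda_s=\langle\eta_s,\theta_s\rangle$ with
\[
\eta_s=R_\rho\cdots\xi_{i_{n+1}},
\qquad
\theta_s=R_\rho\cdots a_0^*\delta_{i_0}.
\]
Let $I$ be the set of labels from $\rho$ onwards, and let $J$ consist of $0$
and the labels up to $\rho$. Then $\eta_s$ depends only on $(s_l)_{l\in I}$ and
$\theta_s$ only on $(s_l)_{l\in J}$. The projections with a given label are
pairwise orthogonal. Repeated use of Bessel's inequality gives
\[
\sum_{(s_l)_{l\in I}}\|\eta_s\|^2\le1,
\qquad
\sum_{(s_l)_{l\in J}}\|\theta_s\|^2\le r,
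\]
where the factor $r$ counts the choices of $\delta_{i_0}$. The sets $I$ and $J$
cover $\{0,\dots,n+1\}$ and both contain $\lambda$ and $\rho$. So
$|I|+|J|\ge n+4$, and the Cauchy--Schwarz inequality yields
\[
\sum_s|\Lambda_s|
\le\bigl(r^{\,n+2-|I|}\cdot r^{\,n+2-|J|}\cdot r\bigr)^{1/2}
\le r^{(n+1)/2}.
\]
Thus $r^{n+2}|c|\le\|h\|\,r^{n+3/2}$ for all $r$.

(iii) Replace only the last layer by $r$ consecutive layers. Then
$\|\sum_s\pm z_s\|\le\sqrt r$. Moreover
$|\Lambda_s|\le\|R_{n+1}(s)\theta\|\,\|\xi_{i_{n+1}(s)}\|$, where
$\|\theta\|\le1$ and $\theta$ does not depend on $s$. So
$\sum_s|\Lambda_s|\le1$ and $r|c|\le\|h\|\sqrt r$ for all $r$.
\end{proof}

\begin{theorem}[Infinite multiples of irreducible representations]
\label{thm:irreps}
Let a unital $C^*$-algebra $A$ act irreducibly on an infinite-dimensional
Hilbert space $H$. Then $\pd\ell^2(\N,H)=\infty$.
\end{theorem}
\begin{proof}
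Otherwise \eqref{eq:homotopy} holds for some $n\ge2$. We use the above
constructions with $h=h_n$ and put $\Lambda=\Lambda_i[R_0,\dots,R_n]$. By
Lemma~\ref{lem:units}(i),
\begin{equation}
\label{eq:one}
1=\Lambda(z_i)=\Lambda(\partial h_nz_i)+\Lambda(h_{n-1}\partial z_i).
\end{equation}
The first summand is $\sum_{\nu=0}^{n+1}(-1)^\nu D_\nu[1]$. By
Lemmas~\ref{lem:expand} and~\ref{lem:vanish} its limit is
\[
\sum_{\lambda=0}^n(-1)^\lambda(c_{\lambda,\lambda}-c_{\lambda+1,\lambda}).
\]
This is zero, because $D_\lambda[R_\lambda]=D_{\lambda+1}[R_\lambda]$.

For the second summand, fix $0\le l\le n$. We claim that, up to an error with
limit zero, $\Lambda(h_{n-1}\partial_lz_i)$ depends on the $l$-th layer only
through $R_l$. For $l=0$ this holds because $h_{n-1}$ is a module map and
$E_{i_0i_1}^*\delta_{i_0}=\delta_{i_1}$. For $0<l<n$ it is
Lemma~\ref{lem:units}(iii). For $l=n$ it follows from
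$E_{i_{n-1}i_n}\delta_{i_n}=\delta_{i_{n-1}}$. Now replace the $l$-th layer by
$r$ consecutive layers and add the $r$ resulting expressions. The dependence on
$R_l$ is linear, and the sum of the $r$ projections is a projection. Hence
\[
r\,|\Lim\Lambda(h_{n-1}\partial_lz_i)|\le\|h_{n-1}\|
\]
for all $r$. So the second summand in \eqref{eq:one} also has limit zero, a
contradiction.
\end{proof}

\section{Explicit Global Homotopies}
\label{sec:positive}

We turn to two situations in which homotopies do exist. Fix continuous
functions $\chi_k\colon[0,\infty)\to[0,1]$ for $k\in\mathbb Z$, supported in
$[2^{k-1},2^{k+1}]$, with $\sum_k\chi_k^2=1$ on $(0,\infty)$.

\begin{lemma}[Dyadic splitting]
\label{lem:split}
Let $g$ be a positive element of a unital $C^*$-algebra $A$. For
$a\in\overline{gA}$ the series
\[
s_g(a)=\sum_{k\in\mathbb Z}\chi_k(g)\otimes\chi_k(g)a
\]
converges in $\overline{gA}\pt A$, and its partial sums have norm at most
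$2\|a\|$. The map $s_g$ is right $A$-linear and splits the multiplication.
\end{lemma}
\begin{proof}
At each point at most two of the $\chi_k$ are non-zero, so
$|\sum\pm\chi_k|\le\sqrt2$. The bound follows from
Lemma~\ref{lem:average}(ii). For $a\in gA$ the series converges absolutely,
since $\|\chi_k(g)g\|\le2^{k+1}$ and $\chi_k(g)=0$ for large $k$, and its
product is $a$. The general case follows by density.
\end{proof}

\subsection{Algebras of Finite Height}

\begin{definition}[Finite height]
A not necessarily unital $C^*$-algebra $A$ has \emph{finite height} if there
are closed ideals $0=I_0\subseteq\dots\subseteq I_N=A$ such that each
$I_k/I_{k-1}$ is a $c_0$-sum of full matrix algebras.
\end{definition}

An algebra has finite height if and only if its unitization does.

\begin{proposition}[Upper bound]
\label{prop:upper}
A separable $C^*$-algebra of finite height has $\db A\le2$.
\end{proposition}
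\begin{proof}
We may assume that $A$ is unital. Each closed ideal has the form
$\overline{gA}$, with $g$ strictly positive in the ideal. By
Lemma~\ref{lem:split} it is a projective right module, and by symmetry it is a
projective left module. Put $B=I_k/I_{k-1}$. This algebra is separable and
nuclear, so $I_k\to B$ has a bounded linear section by the Choi--Effros lifting
theorem \cite{CE76}. Thus $0\to I_{k-1}\to I_k\to B\to0$ is an admissible
projective resolution on either side. Its tensor square is an admissible
projective bimodule resolution of $B\pt B$ of length two.

The bimodule $B$ is a retract of $B\pt B$. Indeed, if $b$ lies in a finite sum
of the matrix blocks, send it to $\int bU\otimes U^*\,dU$, where we integrate
over the unitary group of this sum. The result does not depend on the chosen
sum, and we obtain a contractive bimodule map which splits the multiplication.
So $B$ has projective dimension at most two as a bimodule. Since all extensions
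$0\to I_{k-1}\to I_k\to I_k/I_{k-1}\to0$ are admissible, the long exact
sequence for $\mathrm{Ext}$ gives the same bound for $A$.
\end{proof}

\subsection{Coefficients in $C(\Omega)$}

As in \cite{DESW24}, a pointwise homotopy which is sufficiently canonical
assembles to a global one. Let $(\Omega,d)$ be a compact metric space. We use
normalized cochains, which vanish if one argument is constant and which compute
the same cohomology. Put $u_{k,x}=\chi_k(d(x,\cdot))$. For a normalized bounded
$n$-cochain $\phi$ with $n\ge2$ and values in $C(\Omega)$ define
\begin{equation}
\label{eq:Theta}
(\Theta\phi)(f_1,\dots,f_{n-1})(x)
=-\sum_{k\in\mathbb Z}
\phi\bigl(u_{k,x},\,u_{k,x}(f_1-f_1(x)),\,f_2,\dots,f_{n-1}\bigr)(x).
\end{equation}
In degree one we put $\Theta=0$.

\begin{theorem}[Global homotopy for continuous functions]
\label{thm:homotopy}
Formula \eqref{eq:Theta} defines a normalized cochain with
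$\|\Theta\phi\|\le4\|\phi\|$, and $\delta\Theta+\Theta\delta=\id$ in positive
degrees. In particular, $\HH^n(C(\Omega),C(\Omega))=0$ for all $n\ge1$.
\end{theorem}
\begin{proof}
Convergence and the bound follow from Lemma~\ref{lem:split} with
$g=d(x,\cdot)$. Each summand is continuous in $x$, because $x\mapsto u_{k,x}$
is norm continuous. For Lipschitz $f_1$ the series converges uniformly in $x$.
Such functions are dense, so the sum is always continuous.

By normalization it suffices to check the homotopy identity at a point $x$ on
functions $f_j$ which vanish at $x$. There
$\delta\phi(f_1,\dots,f_{n+1})
=\sum_{i=1}^n(-1)^i\phi(\dots,f_if_{i+1},\dots)$. Using
$\sum_ku_{k,x}^2f_1=f_1$ we obtain, at the point $x$,
\[
(\Theta\delta\phi)(f_1,\dots,f_n)
=\phi(f_1,\dots,f_n)
-\sum_{i=1}^{n-1}(-1)^i(\Theta\phi)(\dots,f_if_{i+1},\dots).
\]
The last sum is $(\delta\Theta\phi)(f_1,\dots,f_n)$.
\end{proof}

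Vanishing in degree two goes back to Kamowitz \cite{Kam62}. We know of no
earlier proof in degrees $n\ge3$, a case raised in \cite{SS95}.

\section{The Dimension Theorems}
\label{sec:theorems}

It remains to find peak systems in the algebras of interest.

\subsection{$C^*$-Algebras}

We use two known facts about a pure state $\omega$ of a $C^*$-algebra $A$ with
spectrum $\hat A$. First, $\omega$ is \emph{excised} by a net of positive
elements $e$ with $\|e\|=\omega(e)=1$. This means that
$\|e(a-\omega(a))e\|\to0$ for all $a\in A$, see \cite[Prop.~2.2]{AAP86}.
Second, if the class of its representation lies in the closure of a set
$S\subseteq\hat A$, then $\omega$ is a weak$^*$ limit of vector states of
representations in $S$, see \cite[3.4.10]{Dix77}.

\begin{proposition}
\label{prop:FDI}
Let $A$ be a unital $C^*$-algebra all of whose irreducible representations are
finite-dimensional. If $A$ does not have finite height, then it has a peak
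system.
\end{proposition}
\begin{proof}
Points of $\hat A$ are closed. Let $\hat A^{(k)}$ be the $k$-th derived set and
$I_k$ the ideal with spectrum $\hat A\setminus\hat A^{(k)}$. Then
$I_k/I_{k-1}$ has discrete spectrum, so it is a $c_0$-sum of matrix algebras.
Hence no $\hat A^{(k)}$ is empty. Let $P^k$ be the set of irreducible
representations on the spaces $\C^d$ whose class lies in $\hat A^{(k)}$, with
unitary equivalence as the equivalence relation.

Put $\omega_x(a)=\langle\pi_x(a)u,u\rangle$. An excising net satisfies
$\|ae\|^2=\|ea^*ae\|\to\omega_x(a^*a)$, and similarly for $\|ea\|$. This is
(P1). Inequivalent representations have distinct maximal ideals as kernels,
which gives (P2).

Let $x\in P^{k+1}$. Its class lies in the closure of $\hat A^{(k)}\setminus F$
for every finite set $F$. So $\omega_x$ is the limit of a net of vector states
$\langle\pi(\cdot)\eta,\eta\rangle$ whose classes lie in $\hat A^{(k)}$ and
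eventually leave each finite set. Choose $b_1=1,b_2,\dots,b_{d_x}\in A$ such
that $\pi_x(b_j)u$ is the $j$-th basis vector. Then
\[
\langle\pi(a)\pi(b_j)\eta,\pi(b_i)\eta\rangle
\longrightarrow\omega_x(b_i^*ab_j)
\]
for all $a\in A$. In particular, the vectors $\pi(b_j)\eta$ are asymptotically
orthonormal. Apply the Gram--Schmidt process to them and extend the result to
an orthonormal basis. Written in these bases, the representations $\pi$ form a
net as required in (P3).
\end{proof}

\begin{theorem}[Homological dimensions of $C^*$-algebras]
\label{thm:Cstar}
Let $A$ be a not necessarily unital $C^*$-algebra.
\begin{enumerate}
\item If $A$ does not have finite height, then $\dg A=\db A=\infty$. More
precisely, some $*$-representation of $A$ on a Hilbert space has infinite
projective dimension.
\item If $A$ is separable, infinite-dimensional and of finite height, then
$\dg A=\db A=2$.
\item If $A$ is finite-dimensional, then $\dg A=\db A=0$.
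\end{enumerate}
\end{theorem}
\begin{proof}
For (i) we pass to the unitization. If there is an infinite-dimensional
irreducible representation, apply Theorem~\ref{thm:irreps}. Otherwise apply
Proposition~\ref{prop:FDI} and Theorem~\ref{thm:peak}.

In (ii), Proposition~\ref{prop:upper} gives $\db A\le2$. All irreducible
representations of an algebra of finite height are finite-dimensional, so $A$
is CCR. By Lykova's theorem \cite{Lyk86}, every infinite-dimensional CCR
algebra has $\dg A\ge2$.

In (iii), the element $\int U\otimes U^*\,dU$ shows that $A$ is a projective
bimodule.
\end{proof}

\begin{corollary}[Global dimension theorem for $C^*$-algebras]
\label{cor:gdt}
Every infinite-dimensional $C^*$-algebra satisfies $\dg A\ge2$.
\end{corollary}
\begin{proof}
Lykova's theorem covers the CCR algebras. All others have $\dg A=\infty$ by
Theorem~\ref{thm:Cstar}(i).
\end{proof}

\begin{corollary}[Continuous functions]
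Let $\Omega$ be an infinite compact metrizable space. Then
$\dg C(\Omega)=\db C(\Omega)$ equals $2$ if some derived set of finite order of
$\Omega$ is empty, and $\infty$ otherwise. In particular, for every $n\ge1$
there is a Banach bimodule $E$ with $\HH^n(C[0,1],E)\ne0$.
\end{corollary}

\subsection{Uniform Algebras}

A \emph{uniform algebra} is a closed unital subalgebra $A\subseteq C(\Omega)$
which separates the points of the compact Hausdorff space $\Omega$. A point $x$
is a \emph{generalized peak point} if for every neighbourhood $U$ of $x$ and
every $\varepsilon>0$ there is $e\in A$ with $e(x)=\|e\|=1$ and
$|e|\le\varepsilon$ outside $U$. We need the following classical facts, see
\cite[Chap.~II]{Gam69}. Restriction to the set of generalized peak points is
isometric. If $A\ne C(\Omega)$, then by Bishop's theorem there is a maximal set
of antisymmetry $S$ with more than one point. The restriction $A|_S$ is a
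uniform algebra without non-constant real-valued functions, and its generalized
peak points are generalized peak points for $A$.

\begin{theorem}[Homological dimensions of uniform algebras]
\label{thm:uniform}
Every uniform algebra $A\subsetneq C(\Omega)$ satisfies $\dg A=\db A=\infty$.
This applies in particular to the disc algebra and to $H^\infty$.
\end{theorem}
\begin{proof}
With $S$ as above, let $P$ be the set of generalized peak points of $A|_S$. It
has more than one point. Suppose that $x$ is isolated in $P$, and choose
$e\in A|_S$ with $e(x)=1$ and $|e|\le\frac12$ on $P\setminus\{x\}$. The powers
of $e$ converge uniformly on $P$, hence in $A|_S$. Their limit is a
non-constant idempotent, which is impossible. So $P$ has no isolated points.

Put $P^k=P$ for all $k$, with equality as the equivalence relation and
$\pi_x(a)=a(x)$. The functions $e$ from the definition of a generalized peak
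point, indexed by $(U,\varepsilon)$, satisfy (P1). Condition (P2) holds since
$A$ separates points, and (P3) since $P$ has no isolated points. Now apply
Theorem~\ref{thm:peak}.
\end{proof}

\begin{remark}[The non-separable case]
Separability is used only in Section~\ref{sec:positive}. For a non-separable
$C^*$-algebra of finite height we do not determine the dimensions, and
Theorem~\ref{thm:homotopy} says nothing about non-metrizable spaces.
\end{remark}

\appendix
\section{Averaging over Signs}
\label{sec:average}

The following estimates are standard. All families are finite, and all random
variables are defined on a finite probability space.

\begin{lemma}
\label{lem:average}
Let $Y,Z,Y_1,\dots,Y_q$ be Banach spaces.
\begin{enumerate}
\item Let $h\colon Y\to Z$ be bounded and linear, $z_s\in Y$ and
$\Lambda_s\in Z^*$. Let $\epsilon_s$ be orthonormal random variables of modulus
one, for instance independent signs. Then
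\[
\Bigl|\sum_s\Lambda_s(hz_s)\Bigr|
\le\|h\|\,\max\Bigl\|\sum_s\bar\epsilon_s\Lambda_s\Bigr\|\,
\max\Bigl\|\sum_s\epsilon_sz_s\Bigr\|.
\]
\item For $y_{l,s}\in Y_l$ we have, in $Y_1\pt\cdots\pt Y_q$,
\[
\Bigl\|\sum_sy_{1,s}\otimes\dots\otimes y_{q,s}\Bigr\|
\le\prod_{l=1}^q\max_{\pm}\Bigl\|\sum_s\pm y_{l,s}\Bigr\|.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
The sum in (i) is the expectation of
$(\sum_s\bar\epsilon_s\Lambda_s)(h\sum_s\epsilon_sz_s)$. For (ii), take
independent signs $\epsilon_{l,s}$ for $l\ge2$ and put
$\epsilon_{1,s}=\epsilon_{2,s}\cdots\epsilon_{q,s}$. The tensor in question is
the expectation of $\bigotimes_l\sum_s\epsilon_{l,s}y_{l,s}$.
\end{proof}

{\footnotesize
\begin{thebibliography}{DESW24}

\bibitem[AAP86]{AAP86} C.~A. Akemann, J.~Anderson, G.~K. Pedersen,
\emph{Excising states of $C^*$-algebras}, Canad. J. Math. 38 (1986).

\bibitem[Ari95]{Ari95} O.~Yu. Aristov, \emph{The global dimension theorem for
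non-unital and certain other separable $C^*$-algebras}, Sb. Math. 186 (1995).

\bibitem[BS74]{BS74} A.~Brunel, L.~Sucheston, \emph{On $B$-convex Banach
spaces}, Math. Systems Theory 7 (1974).

\bibitem[CE76]{CE76} M.-D. Choi, E.~G. Effros, \emph{The completely positive
lifting problem for $C^*$-algebras}, Ann. of Math. 104 (1976).

\bibitem[DESW24]{DESW24} M.~Dippell, C.~Esposito, J.~Schnitzer, S.~Waldmann,
\emph{Global homotopies for differential Hochschild cohomologies},
arXiv:2410.15903.

\bibitem[Dix77]{Dix77} J.~Dixmier, \emph{$C^*$-Algebras}, North-Holland, 1977.

\bibitem[Gam69]{Gam69} T.~W. Gamelin, \emph{Uniform Algebras}, Prentice-Hall,
1969.

\bibitem[Hel72]{Hel72} A.~Ya. Helemskii, \emph{The global dimension of a Banach
function algebra is different from one}, Funct. Anal. Appl. 6 (1972).

\bibitem[Hel89]{Hel89} A.~Ya. Helemskii, \emph{The Homology of Banach and
Topological Algebras}, Kluwer, 1989.

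\bibitem[Hel94]{Hel94} A.~Ya. Helemskii, \emph{31 problems of the homology of
the algebras of analysis}, in: Linear and Complex Analysis Problem Book 3,
Part~I, Lecture Notes in Math. 1573, Springer, 1994.

\bibitem[HKR62]{HKR62} G.~Hochschild, B.~Kostant, A.~Rosenberg,
\emph{Differential forms on regular affine algebras}, Trans. Amer. Math. Soc.
102 (1962).

\bibitem[Joh72]{Joh72} B.~E. Johnson, \emph{Cohomology in Banach algebras},
Mem. Amer. Math. Soc. 127 (1972).

\bibitem[Kam62]{Kam62} H.~Kamowitz, \emph{Cohomology groups of commutative
Banach algebras}, Trans. Amer. Math. Soc. 102 (1962).

\bibitem[KP70]{KP70} S.~Kwapie\'n, A.~Pe{\l}czy\'nski, \emph{The main triangle
projection in matrix spaces and its applications}, Studia Math. 34 (1970).

\bibitem[Lyk86]{Lyk86} Z.~A. Lykova, \emph{A lower estimate of the global
homological dimension of infinite-dimensional CCR-algebras}, Russian Math.
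Surveys 41 (1986).

\bibitem[Mor78]{Mor78} W.~Moran, \emph{The global dimension of $C(K)$},
J. London Math. Soc. (2) 17 (1978).

\bibitem[OAI26]{OAI26} OpenAI, \emph{Vanishing of higher bounded Hochschild
cohomology}, preprint, September 2026, github.com/openai/math.

\bibitem[SS95]{SS95} A.~M. Sinclair, R.~R. Smith, \emph{Hochschild Cohomology
of von Neumann Algebras}, London Math. Soc. Lecture Note Ser. 203, Cambridge
University Press, 1995.

\bibitem[Tab06]{Tab06} S.~B. Tabaldyev, \emph{Additivity of homological
dimensions for a class of Banach algebras}, Funct. Anal. Appl. 40 (2006).

\end{thebibliography}}
\end{document}
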